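\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PSL}{\mathrm{PSL}(2,\R)}
\newcommand{\tPSL}{\widetilde{\mathrm{PSL}}(2,\R)}
\newcommand{\Mod}{\mathrm{Mod}(\Sigma)}
\newcommand{\Rot}{\mathrm{Rot}}
\newcommand{\lie}{\mathfrak{g}}
\newenvironment{pf}[1][Proof]{\medskip\noindent{\bf #1.}}{\hfill$\square$\bigskip}

\begin{document}

\title{Generic 3-manifolds:\\ left-orderings and taut foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Many left-orderable groups owe their orderings to the action of $\tPSL$ on the line. This is the case of the central extensions of Hecke groups $\langle f,h : f^{n+1}=h^2\rangle$ studied by Navas \cite{navas}, and of their cocompact relatives, the lifts of triangle groups. These are fundamental groups of Seifert manifolds, and a central problem of the subject is to decide which other 3-manifolds have a left-orderable group.

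Let $M$ be a closed, orientable, irreducible 3-manifold. If $b_1(M)>0$, then $\pi_1(M)$ is left-orderable \cite{BRW} and $M$ carries a co-orientable taut foliation \cite{gabai}. For rational homology spheres, the {\em L-space conjecture} of Boyer, Gordon, Watson and Juh\'asz \cite{BGW,juhasz} predicts that three properties are equivalent: $\pi_1(M)$ is nontrivial and left-orderable; $M$ carries a co-orientable taut foliation; $M$ is not a Heegaard Floer L-space. The second implies the third \cite{OS,bowden,KR}. The conjecture holds for graph manifolds \cite{BC,HRRW}, and the first property implies the second in Heegaard genus two \cite{li}.

Among hyperbolic manifolds, both behaviors occur. Many have no left-ordering \cite{CD,RSS,CLS}, whereas orderings and foliations are known on intervals of Dehn fillings of many link exteriors \cite{CuD,roberts,LR,KaR}. Small examples do not tell which behavior is typical: in Dunfield's census of about $300{,}000$ hyperbolic rational homology spheres, nearly half are L-spaces \cite{dunfield}. Our aim is to settle this for the model of random 3-manifolds introduced by Dunfield and Thurston \cite{DT}.

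Fix a handlebody $H$ of genus $g\geq2$, with boundary $\Sigma$. Let $\mu$ be a probability measure on the mapping class group $\Mod$ whose support is finite and generates $\Mod$ as a semigroup. Choose $s_1,s_2,\ldots$ independently with law $\mu$, and let $M_n$ be obtained by gluing two copies of $H$ along $s_1\cdots s_n$. With probability tending to $1$, this is a hyperbolic rational homology sphere \cite{DT,maher}.

\bigskip

\noindent{\bf Main Theorem.} {\em There are constants $C,c>0$ such that, with probability at least $1-Ce^{-cn}$, the following hold:}

\smallskip
\noindent-- (i) {\em the group $\pi_1(M_n)$ is left-orderable, and has a non-Abelian representation in $\tPSL$;}

\smallskip
\noindent-- (ii) {\em the manifold $M_n$ carries a co-orientable taut foliation;}

\smallskip
\noindent-- (iii) {\em the manifold $M_n$ is not an L-space.}

\smallskip
\noindent{\em In particular, almost surely, the L-space conjecture holds for all but finitely many of the $M_n$.}

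\bigskip

To our knowledge, neither (i) nor (ii) was known to be generic in any genus. The decay cannot be faster than exponential, since $\mathrm{S}^3$ itself occurs with exponentially small probability for infinitely many $n$.

The idea of the proof is that a long random word contains a long power of a certain product of three Dehn twists, along the boundary curves of a pair of pants. Near this place, $M_n$ resembles a Seifert manifold over a triangle orbifold. We will deform a representation of such a manifold (\S\ref{triangle}), and imitate a foliation of such a manifold (\S\ref{staircase} and \S\ref{closing}).

Twisting amounts to Dehn filling, and both constructions have precedents in that setting. Culler and Dunfield \cite{CuD} order fillings by deforming Abelian representations. Roberts, Li and Kalelkar \cite{roberts,LR,KaR} foliate fillings whose slopes are close to those of a minimal genus surface. For a general exterior, however, the amount of twisting that such methods require depends on the exterior. Here the exterior has complexity of order $n$, while the longest available power has length of order $\log n$. The main point will be that a {\em fixed} amount of twisting suffices. The reason is that the cohomology classes that extend over a random handlebody decay exponentially as one goes deeper inside it. This makes the rest of the manifold, however large, a perturbation of bounded size.

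Foliations are of class $C^0$, and {\em taut} means that every leaf meets a closed transversal. Such a foliation may be isotoped to one to which \cite{bowden,KR} apply (see \cite{calegari,CKR}). Thus (iii) follows from (ii).

\section{Twisting between two expanding words}
\label{setup}

For $\psi\in\Mod$, let $\psi H$ be the handlebody bounded by $\Sigma$ whose meridians are the images under $\psi$ of those of $H$. Thus $M_n=H\cup_\Sigma s_1\cdots s_nH$, and
\begin{equation}\label{recenter}
H\cup_\Sigma \varphi\,\tau\,\psi H\;\cong\;\varphi^{-1}H\cup_\Sigma\tau\,\psi H
\end{equation}
for all $\varphi,\tau,\psi$ in $\Mod$.

Fix standard generators $a_1,b_1,\ldots,a_g,b_g$ of $\pi_1(\Sigma)$ such that the $a_k$ are meridians of $H$. Endow $V=H^1(\Sigma;\R)$ with the Euclidean norm for which the dual basis is orthonormal. The group $\Mod$ acts on $V$ through $\mathrm{Sp}(2g,\Z)$, by $u\alpha=\alpha\circ u_*^{-1}$. The classes that extend over $H$ form a Lagrangian $\Lambda\subset V$.

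By a {\em word} we will mean a sequence $w=(u_1,\ldots,u_m)$ of elements of the finite set $S=\mathrm{supp}(\mu)\cup\mathrm{supp}(\mu)^{-1}$. We write $wH=u_1\cdots u_mH$ and
$$\Lambda_j=u_{j+1}\cdots u_m\Lambda\qquad(0\leq j\leq m).$$
The Lagrangian $\Lambda(w)=\Lambda_0$ consists of the classes that extend over $wH$. We fix a constant $\lambda>0$, to be specified in \S\ref{random}.

\begin{defn}
The word $w$ is {\em $K$-expanding} if, for all $0\leq i\leq j\leq m$ and all $v\in\Lambda_j$,
\begin{equation}\label{expanding}
\|u_{i+1}\cdots u_j\,v\|\;\geq\;K^{-1}\,e^{\lambda(j-i)-\lambda i/4}\,\|v\|.
\end{equation}
\end{defn}

Now fix a pair of pants $R\subset\Sigma$ such that $\Sigma_0=\Sigma\setminus\mathrm{int}(R)$ is connected. Let $\gamma_1,\gamma_2,\gamma_3$ be its boundary curves, with the boundary orientation. The group $\pi_1(\Sigma_0)$ is free of rank $2g-2$, so that the target of the linear map
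$$A:V\oplus V\to H^1(\Sigma_0;\R)\oplus\R^2,\qquad
A(\alpha,\beta)=\big((\alpha-\beta)|_{\Sigma_0},\,\alpha(\gamma_2),\,\alpha(\gamma_3)\big),$$
has dimension $2g$. We fix a Euclidean norm on it.

\begin{defn}
A pair of Lagrangians $(\Lambda^-,\Lambda^+)$ is {\em $K$-regular} if the restriction of $A$ to $\Lambda^-\oplus\Lambda^+$ has an inverse of norm at most $K$. A pair of words $(w^-,w^+)$ is {\em $K$-admissible} if both words are $K$-expanding and $(\Lambda(w^-),\Lambda(w^+))$ is $K$-regular.
\end{defn}

Let $T_1,T_2,T_3$ be Dehn twists of the same handedness, supported in the interior of $R$, along curves parallel to $\gamma_1,\gamma_2,\gamma_3$. Put
$$\tau_2=T_1T_2^{-2}T_3^{-2},\qquad \tau_3=T_1T_2^{-3}T_3^{-3}.$$
The next two propositions contain no randomness. What matters in them is that the threshold for $N$ does not depend on the lengths of the words.

\begin{prop}\label{order}
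{\em For each $K$ there is $N_0$ such that, for all $N\geq N_0$ and every $K$-admissible pair $(w^-,w^+)$, the fundamental group of $w^-H\cup_\Sigma\tau_3^Nw^+H$ has a non-Abelian representation in $\tPSL$.}
\end{prop}

\begin{prop}\label{foliation}
{\em For each $K$ there is $N_0$ such that, for all $N\geq N_0$ and every $K$-admissible pair $(w^-,w^+)$, the manifold $w^-H\cup_\Sigma\tau_2^Nw^+H$ carries a co-orientable taut foliation, provided it is irreducible.}
\end{prop}

From here to the end of \S\ref{closing}, a {\em constant} may depend on $K$, $\lambda$, $S$ and the fixed choices above, but never on the words or on $N$. The letter $C$ denotes a constant whose value may change from line to line.

\section{Representations near the trivial one}
\label{small}

Let $G=\tPSL$, and fix a Euclidean norm on its Lie algebra $\lie$. Taking the logarithms of the images of $a_1,b_1,\ldots,a_g,b_g$, we view the representations $\pi_1(\Sigma)\to G$ close to the trivial one as points of $\lie^{2g}=V\otimes\lie$. In these coordinates, those that factor through $\pi_1(H)$ are the points of $\Lambda\otimes\lie$.

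Choose a base point $o\in\gamma_1$, and represent each $u\in S$ by a homeomorphism fixing $o$. Writing the images of the generators under $u_*^{-1}$ as words, we extend $\rho\mapsto\rho\circ u_*^{-1}$ to a smooth map
$$\hat u(x)=ux+q_u(x)$$
defined near the origin of $V\otimes\lie$. Here $q_u(0)=0$ and
\begin{equation}\label{quadratic}
\|q_u(x)-q_u(x')\|\leq C\max(\|x\|,\|x'\|)\,\|x-x'\|.
\end{equation}
The following lemma is an instance of the Lyapunov--Perron construction of unstable manifolds, in the non-uniform version familiar from Pesin theory.

\begin{lem}\label{unstable}
{\em There is a constant $\varepsilon_0>0$ with the following property. For every $K$-expanding word $w$ there is a map $\Phi$, from the ball of radius $\varepsilon_0$ in $\Lambda(w)\otimes\lie$ to $V\otimes\lie$, whose values are representations that factor through $\pi_1(wH)$. Moreover, $\Phi(0)=0$, and $\alpha\mapsto\Phi(\alpha)-\alpha$ is $C\varepsilon$-Lipschitz on the ball of radius $\varepsilon$, for all $\varepsilon\leq\varepsilon_0$.}
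\end{lem}

\begin{pf}
We omit the factor $\lie$ from the notation. Given $\alpha\in\Lambda_0$ and vectors $e_1,\ldots,e_m$ with $\|e_j\|\leq E\,e^{-\lambda j}$, we first solve the linear system
$$x_{j-1}=u_jx_j+e_j\quad(1\leq j\leq m),\qquad y_0=\alpha,\qquad z_m=0,$$
where $x_j=y_j+z_j$ is the decomposition along $\Lambda_j$ and its orthogonal complement.

The symplectic form identifies $V/\Lambda_j$ isometrically with the dual of $\Lambda_j$. Under this identification, the map $V/\Lambda_j\to V/\Lambda_i$ induced by $u_{i+1}\cdots u_j$ is the inverse transpose of the map $\Lambda_j\to\Lambda_i$. By (\ref{expanding}), its norm is at most $Ke^{\lambda i/4}$. The $z_i$ are determined by descending induction from $z_m=0$, and
$$\|z_i\|\leq\sum_{j>i}Ke^{\lambda i/4}\,E\,e^{-\lambda j}\leq CE\,e^{-3\lambda i/4}.$$
Let $e_j'$ be the orthogonal projection of $u_jz_j+e_j$ to $\Lambda_{j-1}$. Then $\|e_j'\|\leq CEe^{-3\lambda j/4}$ and $y_{j-1}=u_jy_j+e'_j$. Therefore,
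$$y_j=(u_1\cdots u_j)^{-1}\alpha-\sum_{i=1}^j(u_i\cdots u_j)^{-1}e_i',$$
and (\ref{expanding}) yields
$$\|y_j\|\leq Ke^{-\lambda j}\|\alpha\|+CE\sum_{i=1}^je^{-\lambda(j-i)-\lambda i/2}
\leq C(\|\alpha\|+E)\,e^{-\lambda j/2}.$$
Thus the system has a unique solution $\mathbf{x}=L(\alpha,\mathbf{e})$, which is linear in $(\alpha,\mathbf{e})$. For the norm $|\mathbf{x}|=\max_je^{\lambda j/2}\|x_j\|$, it satisfies $|\mathbf{x}|\leq C(\|\alpha\|+E)$.

Now put $Q(\mathbf{x})=(q_{u_j}(x_j))_j$. By (\ref{quadratic}), the map $\mathbf{x}\mapsto L(0,Q(\mathbf{x}))$ is $C\varepsilon$-Lipschitz on the ball $|\mathbf{x}|\leq\varepsilon$. Hence, for $\|\alpha\|$ smaller than a constant, the contraction principle gives a solution of
$$\mathbf{x}=L(\alpha,0)+L(0,Q(\mathbf{x}))$$
which is $C$-Lipschitz in $\alpha$ and vanishes for $\alpha=0$. Let $\Phi(\alpha)=x_0$. Since $x_m\in\Lambda$ and $x_0=\hat u_1\circ\cdots\circ\hat u_m(x_m)$, this is a representation that factors through $\pi_1(wH)$. The last assertion holds because the initial term of $L(\alpha,0)$ is $\alpha$.
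\end{pf}

We next name some elements of $\pi_1(\Sigma,o)$. For $i=2,3$, choose arcs $\sigma_i\subset R$ from $o$ to $\gamma_i$ that meet only at $o$. Put $x_1=\gamma_1$ and $x_i=\sigma_i\gamma_i\sigma_i^{-1}$. Exchanging the indexes $2$ and $3$ if necessary, we have $x_1x_2x_3=1$. Let $\ell_i$ be a loop formed by $\sigma_i$ and a path in $\Sigma_0$. The complement of $\Sigma_0\cup\sigma_2\cup\sigma_3$ is a disc, so $\pi_1(\Sigma)$ is generated by $\pi_1(\Sigma_0)$, $\ell_2$ and $\ell_3$. Notice that $x_1$ and $\ell_i^{-1}x_i\ell_i$ belong to $\pi_1(\Sigma_0)$.

\begin{lem}\label{extension}
{\em Let $(w^-,w^+)$ be $K$-admissible. For all $\zeta=(\zeta_2,\zeta_3)\in\lie^2$ of norm smaller than a constant, there are representations $\rho^\pm:\pi_1(\Sigma)\to G$, depending continuously on $\zeta$, such that:}

\smallskip
\noindent-- {\em $\rho^\pm$ factors through $\pi_1(w^\pm H)$, and its coordinates have norm at most $C\|\zeta\|$;}

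\smallskip
\noindent-- {\em $\rho^-$ and $\rho^+$ coincide on $\pi_1(\Sigma_0)$;}

\smallskip
\noindent-- {\em $\rho^-(x_i)=\exp\zeta_i$ for $i=2,3$.}
\end{lem}

\begin{pf}
Let $\Phi^\pm$ be given by Lemma \ref{unstable}, and put $\rho^-=\Phi^-(\alpha)$ and $\rho^+=\Phi^+(\beta)$. Send $(\alpha,\beta)$ to the list formed by the differences $\log\rho^-(c)-\log\rho^+(c)$, where $c$ runs over a free basis of $\pi_1(\Sigma_0)$, and by $\log\rho^-(x_2)$ and $\log\rho^-(x_3)$. On the ball of radius $\varepsilon$, this map differs from $A\otimes id_\lie$ by a $C\varepsilon$-Lipschitz map that vanishes at the origin. The inverse of its linear part has norm at most $C$. The lemma then follows from the inverse function theorem for Lipschitz maps.
\end{pf}

\section{Deforming a lifted triangle group}
\label{triangle}

We now prove Proposition \ref{order}. Put $(n_1,n_2,n_3)=(N,-3N,-3N)$. Our model is the group
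$$\big\langle x_1,x_2,x_3 : x_1x_2x_3=1,\ x_1^{n_1}=x_2^{n_2}=x_3^{n_3}\big\rangle,$$
which is a central extension of a triangle group. Its representations in $G$ are classical (compare \cite{EHN}). The useful feature is that, for large $N$, one of them sends all three generators close to the identity.

The map $\tau_3^N$ fixes $\pi_1(\Sigma_0)$ pointwise. The arc $\sigma_i$ enters $R$ through $\gamma_1$ and leaves it through $\gamma_i$. We fix the common handedness of the twists so that
\begin{equation}\label{twist}
\tau_3^N(\ell_i)=x_1^{-n_1}x_i^{n_i}\ell_i\qquad(i=2,3).
\end{equation}

For $p$ in the hyperbolic plane, let $\theta\mapsto\Rot(p,\theta)$ be the one-parameter subgroup of $G$ that lifts the rotations of angle $\theta$ about $p$. The element $\Rot(p,2\pi)$ is central and does not depend on $p$. If three elements $\Rot(p_i,\theta_i)$ have trivial product, then taking traces in $\mathrm{SL}(2,\R)$ gives
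\begin{equation}\label{trace}
\cos\frac{\theta_3}2=\cos\frac{\theta_1}2\cos\frac{\theta_2}2-\cosh d(p_1,p_2)\,\sin\frac{\theta_1}2\sin\frac{\theta_2}2,
\end{equation}
and similarly after permuting the indexes.

Let $t=(t_1,t_2,t_3)$ range over the cube $\mathcal{Q}=[2\pi-\frac1{10},2\pi+\frac1{10}]^3$, and put $\theta_i=t_i/n_i$. Then $\theta_2,\theta_3<0$ and $\theta_1>|\theta_2|+|\theta_3|$. For large $N$, there is therefore a hyperbolic triangle $p_1p_2p_3$ with angles
$$\pi-\theta_1/2,\qquad|\theta_2|/2,\qquad|\theta_3|/2.$$
We place $p_1$ at a fixed point and $p_2$ on a fixed ray issuing from it. We orient the triangle so that the rotations about its vertices by minus twice the angles have trivial product. These rotations are the projections of $X_i=\Rot(p_i,\theta_i)$. By (\ref{trace}), as $N$ goes to infinity,
$$\cosh d(p_1,p_2)=\frac{\theta_1^2+\theta_2^2-\theta_3^2}{2\,\theta_1|\theta_2|}+o(1),$$
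which lies between $5/4$ and $2$. The same bounds hold for $\cosh d(p_1,p_3)$. Hence the $X_i$ tend to the identity, uniformly on $\mathcal{Q}$. The product $X_1X_2X_3$ is central and close to the identity, so it is trivial.

For $N$ larger than a constant, Lemma \ref{extension} gives representations $\rho^\pm$, continuous in $t$, with $\rho^-(x_i)=X_i$ for all $i$. Put
$$c_i=\rho^+(\ell_i)\,\rho^-(\ell_i)^{-1}\qquad(i=2,3).$$
As $N$ grows, these elements tend to the identity, uniformly in $t$ {\em and in the pair of words}. Since $\rho^-$ and $\rho^+$ agree on $x_1$ and on $\ell_i^{-1}x_i\ell_i$, we have
$$\rho^+(x_1)=\Rot(p_1,\theta_1),\qquad\rho^+(x_i)=\Rot(c_ip_i,\theta_i)\quad(i=2,3).$$
These three elements also have trivial product, so (\ref{trace}) shows that $d(p_1,c_2p_2)=d(p_1,p_2)$. This distance is bounded away from zero. There is thus a unique small angle $\delta_1$ such that $h=\Rot(p_1,-\delta_1)$ sends $p_2$ to $c_2p_2$.

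The element $h$ conjugates $X_i$ to $\rho^+(x_i)$ for $i=1,2$, hence also for $i=3$. In particular, $hp_3=c_3p_3$. For $i=2,3$, the element $h^{-1}c_i$ then fixes $p_i$ and is close to the identity. Therefore,
$$c_i=\Rot(p_1,-\delta_1)\,\Rot(p_i,\delta_i)\qquad(i=2,3),$$
where $\delta_1,\delta_2,\delta_3$ are continuous functions of $t$. They are bounded by $1/10$ once $N$ is larger than a constant.

By Brouwer's theorem, there is $t\in\mathcal{Q}$ such that $t_i=2\pi+\delta_i(t)$ for all $i$. For this value of $t$ the central factors cancel, and
$$X_1^{-n_1}X_i^{n_i}=\Rot(p_1,-t_1)\,\Rot(p_i,t_i)=c_i\qquad(i=2,3).$$
By (\ref{twist}), this means that $\rho^+=\rho^-\circ\tau_3^N$. Hence $\rho^-$ kills the meridians of both $w^-H$ and $\tau_3^Nw^+H$, and induces a representation of the fundamental group of their union. It is non-Abelian because $p_1\neq p_2$. This proves Proposition \ref{order}.

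\section{A long staircase}
\label{staircase}

We turn to Proposition \ref{foliation}. Let $M=w^-H\cup_\Sigma\tau_2^Nw^+H$, and let $X$ be the exterior of the link $\partial R$ in $w^-H\cup_\Sigma w^+H$. We view $R$ as properly embedded in $X$, and denote by $r\in H^1(X;\Z)$ its dual class. Let $m_i$ be the meridians, oriented so that $r(m_i)=1$. Twisting is the same as Dehn surgery with respect to the framing given by $\Sigma$. Thus $M$ is the filling of $X$ along the slopes
$$f_1=N\,l_1-m_1,\qquad f_2=2N\,l_2-m_2,\qquad f_3=2N\,l_3-m_3,$$
where $l_i=\pm\gamma_i$. The sign for $i=1$ is opposite to the other two, so $l_1$ is homologous to $l_2+l_3$.

Recall that $\chi_-(F)$ is the sum of $\max(0,-\chi)$ over the components of a surface $F$. The Thurston norm $\|\cdot\|_T$ is the seminorm on $H^1(X;\R)$ whose value on an integral class is the minimum of $\chi_-$ over the dual surfaces \cite{thurston}. The next lemma is the only place in the proof of Proposition \ref{foliation} where admissibility is used.

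\begin{lem}\label{norm}
{\em There are a constant $C_0\in\mathbb{N}$ and a rational class $\xi\in H^1(X;\R)$ such that}
$$\xi(l_1)=2,\qquad\xi(l_2)=\xi(l_3)=1,\qquad|\xi(m_i)|\leq C_0,\qquad\|\xi\|_T\leq C_0.$$
\end{lem}

\begin{pf}
By regularity, there are rational classes $\alpha\in\Lambda(w^-)$ and $\beta\in\Lambda(w^+)$ of norm at most $C$ that agree on $\Sigma_0$ and take the value $1$ on $l_2$ and $l_3$. They also agree on $R$.

Write $X=w^-H\cup Y\cup w^+H$, where $Y$ is the exterior of $\partial R\times\{0\}$ in $\Sigma\times[-1,1]$. By the Mayer--Vietoris sequence, two classes on the ends of $Y$ that agree on $\Sigma_0$ and on $R$ extend over $Y$. We fix a rational linear extension operator once and for all. This gives a class $\xi$ on $X$ whose restriction to $Y$ is bounded. In particular, the $\xi(m_i)$ are bounded.

If $w^-=(u_1,\ldots,u_m)$, cut $w^-H$ into the mapping cylinders of $u_1,\ldots,u_m$ and a copy of $H$. On the $j$-th cutting surface, $\xi$ reads as $(u_1\cdots u_j)^{-1}\alpha$. By (\ref{expanding}) for $i=0$, this has norm at most $Ce^{-\lambda j}$. Do the same with $w^+H$. Then $X$ is a chain of pieces taken from a finite list, and the norms of the restrictions of $\xi$ to the pieces have sum at most $C$.

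Fix a triangulation of $\Sigma$, and a rational linear choice of a simplicial cocycle in each class of $V$. For each piece $P$ of the list, fix a triangulation and a rational linear choice of cocycles for $H^1(P;\R)$ that restrict to the previous choices on the ends of $P$. (This is arranged by adding coboundaries.) The pieces form a chain and are glued along connected surfaces, so the cocycles fit together into a representative $\omega$ of $\xi$. Moreover,
$$\sum_{\Delta}\ \sum_{e\subset\Delta}|\omega(e)|\leq C,$$
where $\Delta$ ranges over the tetrahedra and $e$ over their edges.

Choose $k\in\mathbb{N}$ such that $k\omega$ is integral. This cocycle defines a map $X\to\R/\Z$ which is affine on simplices. The preimage of $1/2$ is a surface dual to $k\xi$, made of at most $Ck$ triangles and quadrilaterals. Hence $\|k\xi\|_T\leq Ck$.
\end{pf}

From now on we will only use the existence of $R$ and $\xi$. This allows us to assume that $X$ is irreducible. Indeed, every sphere in $X$ separates, since $M$ is irreducible. No sphere separates one boundary torus from the other two: the relation $l_1=l_2+l_3$ would then force the corresponding $l_i$ to vanish in $H_1(X)$, whereas $\xi(l_i)\neq0$. Thus $X=X'\#Z$, with $X'$ irreducible and $Z$ closed. The circles along which $R$ meets the connecting sphere are not parallel to any $l_i$, so they bound discs in $R$. Replacing discs, we may move $R$ into $X'$. Cutting a surface along the sphere and capping it off does not increase $\chi_-$, so Lemma \ref{norm} holds for $X'$. Finally, if the filling $M'$ of $X'$ carries a taut foliation, then $M'\neq\mathrm{S}^3$ by Novikov's theorem. Since $M=M'\#Z$ is irreducible, this gives $M=M'$.

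Assume then that $X$ is irreducible. It is not a solid torus, so its boundary is incompressible. It follows that
$$\|r\|_T=1.$$
Indeed, $\chi_-(R)=1$. On the other hand, a surface dual to $r$ has an odd number of essential boundary curves on each of the three tori, whereas each component with $\chi\geq0$ has an even number of them.

Here is the model that we want to find inside $X$. Fix a closed $1$-form $\eta$ on $R$ with periods $2,1,1$ along $l_1,l_2,l_3$, whose restriction to $\partial R$ has no zero. The fibers of the map
$$p:R\times\R\to\R/\Z,\qquad p(x,z)=z+\int^x\!\eta,$$
form a foliation that we call the {\em staircase}. It is invariant under vertical translations, and each leaf is a copy of the infinite cyclic cover $\widetilde R$ of $R$ associated to $\eta$. The circles $\gamma_i\times\{z\}$ are transverse to it.

\begin{lem}\label{surface}
{\em For $N$ larger than a constant, there are $k\in\mathbb{N}$ and a norm-minimizing surface $F\subset X$ without closed components such that:}

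\smallskip
\noindent-- {\em on each torus, $\partial F$ is a family of coherently oriented essential curves, dual to the restriction of $k(\xi+2Nr)$;}

\smallskip
\noindent-- {\em a neighborhood of $R$ may be identified with $R\times[0,h]$, where $h\geq2N-C$, so that $F$ meets it in $p^{-1}(\frac1k\Z/\Z)$.}
\end{lem}

\begin{pf}
Choose $k$ such that $k\xi$ is integral, and consider the sequence of integers
$$d_j=\|k\xi+jr\|_T-j\qquad(j\geq0).$$
It is convex. Since $\|r\|_T=1$, it is non-increasing and $|d_j|\leq kC_0$. Its increments are therefore non-positive integers which, once they vanish, vanish forever. Hence $d_j$ is constant for $j\geq2kC_0$. In particular,
\begin{equation}\label{linear}
\|k(\xi+2Nr)\|_T=\|k(\xi+2C_0r)\|_T+2k(N-C_0).
\end{equation}

Let $F_0$ be an incompressible norm-minimizing surface dual to $k(\xi+2C_0r)$, with no sphere or disc components. Joining adjacent boundary curves of opposite orientations by annuli, we may assume that $\partial F_0$ is coherently oriented on each torus. We make it meet $\partial R$ minimally. There are then $2k$ intersection points of one sign on $\gamma_1$, and $k$ of the other sign on each of $\gamma_2$ and $\gamma_3$.

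Each arc of $F_0\cap R$ joins points of opposite signs. Hence these arcs are $k$ parallel copies of an arc $a$ from $\gamma_1$ to $\gamma_2$, and $k$ parallel copies of an arc $b$ from $\gamma_1$ to $\gamma_3$. They cut $R$ into discs, so the circles of $F_0\cap R$ may be removed by an isotopy.

Let $F$ be the oriented sum of $F_0$ with $2k(N-C_0)$ parallel copies of $R$. Its boundary is as required. The sum is performed along arcs, so it creates no sphere. It creates no disc because $\partial X$ is incompressible. By (\ref{linear}), $F$ is norm-minimizing, and it remains so after we discard its closed components.

Near $R$, choose product coordinates in which $F_0$ is vertical and the copies of $R$ lie at successive heights in $\frac1k\Z$. They occupy an interval of length about $2(N-C_0)$. Away from the ends of this interval, a sheet of $F$ is shifted by $k$ levels, that is, by one unit, when it crosses the copies of $a$ or those of $b$. Thus $F$ is given there by $z+\int^x\eta'\in\frac1k\Z$, where $\eta'$ is a closed form concentrated near $a\cup b$ and cohomologous to $\eta$. A change of coordinates $z\mapsto z+\phi(x)$, with $\phi$ bounded independently of $k$, turns $\eta'$ into $\eta$.
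\end{pf}

We will use two results of Gabai \cite[Lemma 3.12, Theorems 4.2 and 5.1]{gabai}. First, decomposing a taut sutured manifold along a product disc gives a taut sutured manifold. Second, a connected taut sutured manifold with a nonempty family of annular sutures carries a co-oriented foliation with the following properties: it is tangent to the two horizontal parts of the boundary; it is transverse to the sutures, and has no Reeb annulus on them; and every leaf meets a closed transversal or a transverse arc with endpoints on the horizontal boundary.

\begin{lem}\label{initial}
{\em There are a constant $C_1$ and a co-oriented taut foliation $\mathcal{F}$ of $X$, transverse to $\partial X$, such that $F$ is a union of leaves and $\mathcal{F}$ coincides with the staircase on $R\times[C_1,h-C_1]$.}
\end{lem}

\begin{pf}
The surface $F$ is norm-minimizing and has no closed component, and $\partial X$ is incompressible. Hence $F$ is incompressible, and cutting $X$ along it gives a taut sutured manifold $X_F$.

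The lifts of $a$ and $b$ cut a leaf $\widetilde R\subset p^{-1}(0)$ into a sequence of discs indexed by $\Z$. Let $R'$ be a union of consecutive discs such that the vertical translates $R'+s$, with $0\leq s\leq1$, lie in $R\times[0,h]$ and cover $R\times[C_1,h-C_1]$. For $0\leq j<k$, the translates with $j/k\leq s\leq(j+1)/k$ fill a product $R'\times I$ in $X_F$. The frontier of $R'$ in $\widetilde R$ consists of arcs, so these products are attached to the rest of $X_F$ along product discs. The rest is therefore taut, and we endow it with Gabai's foliation.

On each suture, this foliation is the suspension of a homeomorphism of an interval. After an isotopy, it thus matches the staircase along the product discs. We foliate the products by the staircase and glue everything back.

The closed transversal $\gamma_1\times\{h/2\}$ meets all the sheets $R'+j/k$. Every component of $F$ contains one of these sheets, since its boundary crosses some $\gamma_i\times\{h/2\}$. Therefore, a transverse arc from $F$ to $F$ may be closed up along $F$ and $\gamma_1\times\{h/2\}$, and then perturbed into a closed transversal. Hence $\mathcal{F}$ is taut.
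\end{pf}

\section{Closing up the boundary leaves}
\label{closing}

The foliation $\mathcal{F}$ does not extend to $M$ yet. We will see that the error is bounded, whereas the room available for correcting it grows with $N$.

Put $(k_1,k_2,k_3)=(2,1,1)$. On the $i$-th boundary torus, we represent $l_i$ by the closed transversal $\gamma_i\times\{C_1\}$, and we identify it with $\R/k_i\Z$ by integrating $\eta$. Every half-leaf of the boundary foliation accumulates on a closed leaf. Closed leaves are parallel to $\partial F$, so they cross $l_i$. Hence there is a first return map to $l_i$, which we take in the direction of increasing $z$.

The curves $l_i$ and $f_i$ form a basis of the homology of the torus. This basis singles out a lift $\Theta_i:\R\to\R$ of the return map, which commutes with $x\mapsto x+k_i$. It is the lift that would be the identity if all the leaves were closed and of slope $f_i$. Since
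$$(\xi+2Nr)(l_i)=k_i,\qquad(\xi+2Nr)(f_i)=-\xi(m_i),$$
the closed leaves have direction $f_i+\xi(m_i)\,l_i/k_i$. Thus the translation number of $\Theta_i$ is $\pm\xi(m_i)$, and
\begin{equation}\label{bounded}
|\Theta_i(x)-x|\leq C_0+2\qquad\mbox{for all }x\in\R.
\end{equation}

Let us say that a homeomorphism of $\R$ commuting with $x\mapsto x+k_i$ is {\em elementary} if it is supported in $[t,t+\frac12]+k_i\Z$ for some $t$.

\begin{lem}\label{fragment}
{\em The map $\Theta_i^{-1}$ is a product of at most $C$ elementary homeomorphisms.}
\end{lem}

\begin{pf}
Interpolating linearly between the identity and $\Theta_i^{-1}$, and using (\ref{bounded}), we write $\Theta_i^{-1}$ as a product of at most $C$ maps that move points by at most $1/100$. Let $\phi$ be one of them. Choose $\phi'$ commuting with $x\mapsto x+k_i$, supported in the $\frac1{16}$-neighborhood of $\frac14\Z$, and equal to $\phi$ on $\frac14\Z$. Both $\phi'$ and $\phi'^{-1}\phi$ are products of $4k_i$ elementary maps.
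\end{pf}

We will realize each factor by a well-known device: a handle in a leaf can absorb any holonomy (compare \cite{EHN,gabai2}).

The surface $\widetilde R$ does contain a handle. Indeed, $R$ retracts onto a wedge of two loops parallel to $l_2$ and $l_3$. Since $l_1=l_2+l_3$, incoming and outgoing edges alternate around the vertex. In $\widetilde R$, the two edges from the $j$-th vertex to the next one form a simple closed curve, and two consecutive such curves cross exactly once.

Joining a neighborhood of these two curves to the boundary by a band, we find a one-holed torus $P_i$ in a leaf of the staircase that meets $\partial R\times\R$ in a single arc $J_i\subset\gamma_i\times\R$. The translates $P_i+s$, with $0\leq s\leq\frac12$, lie in distinct leaves. They form a {\em box} $P_i\times[0,\frac12]$, foliated as a product. The vertical translates of this box will also be called boxes. The boundary leaves that cross a box form an interval of length $\frac12$ in $\R/k_i\Z$, and this interval may be placed anywhere by translating the box.

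Every increasing homeomorphism $\phi$ of an interval is conjugate to $\phi^2$, and hence is a commutator. We may therefore replace the product foliation of a box by a suspension over $P_i$ whose holonomy along $\partial P_i$ is any given $\phi$. We arrange that it be horizontal over $\partial P_i\setminus J_i$. The result is again a co-oriented foliation of $X$, transverse to the boundary. On $\partial X$, the only change is that the leaves crossing the rectangle $J_i\times[0,\frac12]$ undergo the holonomy $\phi$.

This operation preserves tautness. Indeed, since $\partial P_i\setminus J_i$ is connected, each old leaf remains connected when the box is removed. A transverse arc inside the box joins the same old leaves as a transverse arc lying just outside it. Hence each old leaf meets a closed transversal that avoids the box. Finally, each new leaf contains what remains of some old leaf.

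Now suppose that $N$ is larger than a suitable constant. Since $h\geq2N-C$, the region $R\times[C_1,h-C_1]$ contains, at pairwise disjoint ranges of heights, one box for each of the factors given by Lemma \ref{fragment} for $i=1,2,3$. We place them in the order and in the positions that these factors prescribe, and perform the operation above in each. This replaces $\Theta_i$ by $\Theta_i\circ\Theta_i^{-1}=id$.

All the boundary leaves on the $i$-th torus are now closed and of slope $f_i$. Capping them off by the meridian discs of the filling solid tori, we obtain a co-oriented taut foliation of $M$. This proves Proposition \ref{foliation}.

\section{Finding the twists in a random word}
\label{random}

We first recall some classical facts on products of random matrices, due to Furstenberg, Guivarc'h and Raugi, and Goldsheid and Margulis (see \cite[Part A, Chapters III and IV]{BL} and \cite{BQ}). For $1\leq k\leq g$, let $W_k\subset\bigwedge^kV$ be the span of the $k$-vectors of the isotropic $k$-planes. The group $\mathrm{Sp}(2g,\Z)$ acts on $W_k$ strongly irreducibly and proximally. We view Lagrangians as points of the projective space of $W_g$. Let $\Pi_d$ denote either $s_1\cdots s_d$ or its inverse, and let $\lambda_1\geq\cdots\geq\lambda_{2g}$ be the Lyapunov exponents on $V$, which are the same in both cases. As $d$ goes to infinity:

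\medskip
\noindent-- (a) $\frac1d\log\|\Pi_d\,x\|$ converges in probability to $\lambda_1+\cdots+\lambda_k$, uniformly over unit vectors $x\in W_k$; moreover, $\lambda_g>0$.

\smallskip
\noindent-- (b) $\mathrm{dist}(\Pi_d\Lambda',\Pi_d\Lambda)$ converges in probability to $0$, uniformly over Lagrangians $\Lambda'$.

\smallskip
\noindent-- (c) $\Pi_d\Lambda$ converges in law to a measure that gives zero mass to every proper projective subspace.

\medskip

We fix $\lambda=\lambda_g/4$. If $v$ is a unit vector of a Lagrangian $\Lambda'$, then a unit $g$-vector of $\Lambda'$ may be written as $x=v\wedge x'$, with $x'$ a unit vector of $W_{g-1}$. Hence $\|\Pi_dv\|\geq\|\Pi_dx\|/\|\Pi_d\|_{W_{g-1}}$. By (a), the probability that
\begin{equation}\label{block}
\|\Pi_d\,v\|\geq e^{2\lambda d}\|v\|\qquad\mbox{for all }v\in\Lambda'
\end{equation}
tends to $1$, uniformly in $\Lambda'$.

\begin{lem}\label{regular}
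{\em There is $K_0$ such that, for all large $d$, the following holds. If $\Pi$ and $\Pi'$ are independent copies of $s_1\cdots s_d$, then $(\Pi^{-1}\Lambda,\Pi'\Lambda)$ is $K_0$-regular with probability at least $1/2$.}
\end{lem}

\begin{pf}
The determinant of $A$ on $\Lambda^-\oplus\Lambda^+$ is a bilinear form in the $g$-vectors of $\Lambda^-$ and $\Lambda^+$. Let us check that it is nonzero. Take a symplectic basis $v_1,\ldots,v_g,v_1',\ldots,v_g'$ of $V$ in which $v_1,v_2$ are dual to $\gamma_2,\gamma_3$. Then $A(\alpha,\beta)=0$ means that $\alpha-\beta\in\langle v_1,v_2\rangle$ and that $\alpha$ has no component along $v_1',v_2'$. For
$$\Lambda^-=\langle v_1',\ldots,v_g'\rangle,\qquad\Lambda^+=\langle v_1',v_2',v_3,\ldots,v_g\rangle,$$
this forces $\alpha=\beta=0$.

By (c) and Fubini's theorem, the determinant is almost surely nonzero for the limit law of the pair. For large $K_0$, the open set where the inverse has norm less than $K_0$ therefore has limit measure greater than $1/2$.
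\end{pf}

We will say that an event is {\em almost certain} if it fails with probability exponentially small in $n$.

\begin{prop}\label{pattern}
{\em There are $K$ and $d$ with the following property. Let $\tau\in\Mod$, and let $N$ be a positive multiple of $d$. Then it is almost certain that, for some $i<j$, we have $s_{i+1}\cdots s_j=\tau^N$, and the pair}
$$w^-=(s_i^{-1},\ldots,s_1^{-1}),\qquad w^+=(s_{j+1},\ldots,s_n)$$
{\em is $K$-admissible.}
\end{prop}

\begin{pf}
Let $e^B$ bound the norms of the elements of $S$ acting on $V$. Choose $\kappa\in(0,1)$ such that $\kappa(2\lambda+B)\leq\lambda/4$. Choose $\varepsilon>0$ such that moving each Lagrangian of a $K_0$-regular pair by at most $\varepsilon$ gives a $2K_0$-regular pair. Finally, take $d$ so large that Lemma \ref{regular} applies and that, for every $\Lambda'$, both (\ref{block}) and
\begin{equation}\label{close}
\mathrm{dist}(\Pi_d\Lambda',\Pi_d\Lambda)\leq\varepsilon
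\end{equation}
hold with probability at least $1-\kappa/20$.

Divide $s_1,\ldots,s_n$ into $n'=\lfloor n/d\rfloor$ consecutive {\em blocks} of length $d$, followed by fewer than $d$ letters. Let $\pi_t$ be the product of the $t$-th block. We call this block {\em right-good} if (\ref{block}) and (\ref{close}) hold for $\pi_t$ and $\Lambda'=s_{td+1}\cdots s_n\Lambda$. We call it {\em left-good} if they hold for $\pi_t^{-1}$ and $\Lambda'=(\pi_1\cdots\pi_{t-1})^{-1}\Lambda$. Conditionally on all the letters to its right, a block is right-good with probability at least $1-\kappa/20$. By Azuma's inequality, it is almost certain that at most $\kappa n'/10$ blocks fail to be right-good.

Say that a block is {\em right-excellent} if, for every $q\geq1$, at most $\kappa q$ of the $q$ consecutive blocks that start with it fail to be right-good. Such a block is right-good, since $\kappa<1$. Going from left to right, we may cover the blocks that are not right-excellent by disjoint intervals, in each of which the proportion of failures exceeds $\kappa$. Hence, almost certainly, there are at most $n'/10$ such blocks. We define {\em left-excellent} blocks symmetrically, and the same estimate holds for them.

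Suppose that $(u_1,\ldots,u_m)$ is the final segment of $s_1,\ldots,s_n$ that starts with a right-excellent block. For $i\leq j$, the letters $u_{i+1},\ldots,u_j$ form a number of right-good blocks, together with at most $\kappa j+2d$ other letters. Thus, for every unit vector $v\in\Lambda_j$,
\begin{align*}
\log\|u_{i+1}\cdots u_jv\|&\geq2\lambda(j-i)-(2\lambda+B)(\kappa j+2d)\\
&\geq\lambda(j-i)-\lambda i/4-2d(2\lambda+B).
\end{align*}
The word is therefore $K$-expanding for $K=\max\{2K_0,e^{2d(2\lambda+B)}\}$. The same holds for the word of inverses read leftwards from a left-excellent block. Notice that $K$ depends neither on $\tau$ nor on $N$.

Write $\tau$ as a nonempty product of elements of $\mathrm{supp}(\mu)$, and repeat this product $N$ times. This gives a word representing $\tau^N$, whose length is $qd$ for some integer $q$. For $1\leq t<n'-q$, let $E_t$ be the event that the blocks $t+1,\ldots,t+q$ spell this word. Its probability $p_0>0$ does not depend on $t$ or $n$. Let $E_t'$ be the event that $E_t$ holds and $(\pi_t^{-1}\Lambda,\pi_{t+q+1}\Lambda)$ is $K_0$-regular. It has probability at least $p_0/2$. The events $E_t'$ are independent when $t$ runs over a residue class modulo $q+2$. Hence, almost certainly, at least $p_0n'/3$ of them occur.

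Let $D_t$ be the event that the block $t+q+1$ is not right-excellent. It depends only on the letters to the right of the block $t+q$. When $t$ runs downwards over a residue class modulo $q$, the variables $\mathbf{1}_{D_t}(\mathbf{1}_{E_t}-p_0)$ are therefore bounded martingale differences. By Azuma's inequality, it is almost certain that
$$\sum_t\mathbf{1}_{D_t\cap E_t}\;\leq\;p_0\sum_t\mathbf{1}_{D_t}+\frac{p_0n'}{40}\;\leq\;\frac{p_0n'}8.$$
The same bound holds for the number of $t$ such that $E_t$ occurs and the block $t$ is not left-excellent.

Since $1/3>1/8+1/8$, there is almost certainly an index $t$ such that $E_t'$ occurs, the block $t$ is left-excellent, and the block $t+q+1$ is right-excellent. Put $i=td$ and $j=(t+q)d$. Both words $w^\pm$ are then $K$-expanding. By (\ref{close}), their Lagrangians form a $2K_0$-regular pair.
\end{pf}

\begin{pf}[Proof of the Main Theorem]
Take $K$ and $d$ from Proposition \ref{pattern}. Then take a multiple $N$ of $d$ for which Propositions \ref{order} and \ref{foliation} apply. Lubotzky, Maher and Wu \cite{LMW} proved that the Hempel distance of the splitting of $M_n$ grows linearly in $n$, outside an event of exponentially small probability. In particular, $M_n$ is almost certainly irreducible.

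Apply Proposition \ref{pattern} to $\tau_3$. By (\ref{recenter}) and Proposition \ref{order}, it is almost certain that $\pi_1(M_n)$ has a non-Abelian representation in the left-orderable group $\tPSL$. By \cite[Theorem 1.1]{BRW}, the fundamental group of a closed, orientable, irreducible 3-manifold is left-orderable whenever it has a nontrivial homomorphism to a left-orderable group. This gives (i).

Applying Proposition \ref{pattern} to $\tau_2$ and using Proposition \ref{foliation}, we obtain (ii), and hence (iii). The last assertion follows from the Borel--Cantelli lemma.
\end{pf}

\section{Some questions and comments}

\noindent{\bf Local indicability.} The central extensions of Hecke groups are locally indicable, and so they admit Conradian orderings besides the non-Conradian ones studied in \cite{navas}. Generic 3-manifold groups behave differently. Since $H_1(M_n;\Z)$ is finite with probability tending to $1$ \cite{DT}, they are left-orderable but have no Conradian ordering. We do not know whether they have isolated orderings.

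\bigskip

\noindent{\bf Orderings versus foliations.} We have verified the L-space conjecture for generic manifolds by proving its three properties, and we have not established any new implication between them. In particular, the ordering and the foliation come from two different places of the random word. It would be interesting to know whether the representation of \S\ref{triangle} is the holonomy of a transversely projective taut foliation.

\bigskip

\noindent{\bf Homology spheres.} Both constructions rest on the inequality $\lambda_g>0$. If one alters a Heegaard splitting of $\mathrm{S}^3$ by a random walk on the Torelli group, then one obtains integral homology spheres, and all the Lyapunov exponents vanish. Our estimates say nothing in that case.

\bigskip

\noindent{\bf Main Question.} Does a random integral homology sphere of Heegaard genus $g\geq3$ have a left-orderable fundamental group? Does it carry a taut foliation?

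\begin{small}
\begin{thebibliography}{99}

\bibitem{BQ} Y. Benoist and J.-F. Quint. {\em Random walks on reductive groups.} Springer (2016).

\bibitem{BL} P. Bougerol and J. Lacroix. {\em Products of random matrices with applications to Schr\"odinger operators.} Birkh\"auser (1985).

\bibitem{bowden} J. Bowden. Approximating $C^0$-foliations by contact structures. {\em Geom. Funct. Anal.} {\bf 26} (2016).

\bibitem{BC} S. Boyer and A. Clay. Foliations, orders, representations, L-spaces and graph manifolds. {\em Adv. Math.} {\bf 310} (2017).

\bibitem{BGW} S. Boyer, C. Gordon and L. Watson. On L-spaces and left-orderable fundamental groups. {\em Math. Ann.} {\bf 356} (2013).

\bibitem{BRW} S. Boyer, D. Rolfsen and B. Wiest. Orderable 3-manifold groups. {\em Ann. Inst. Fourier} {\bf 55} (2005).

\bibitem{calegari} D. Calegari. Leafwise smoothing laminations. {\em Algebr. Geom. Topol.} {\bf 1} (2001).

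\bibitem{CD} D. Calegari and N. Dunfield. Laminations and groups of homeomorphisms of the circle. {\em Invent. Math.} {\bf 152} (2003).

\bibitem{CLS} A. Clay, J. Lu and T. Staruch. A combinatorial approach to obstructing left-orderability of Dehn fillings. arXiv:2607.15603 (2026).

\bibitem{CKR} V. Colin, W. Kazez and R. Roberts. Taut foliations. {\em Comm. Anal. Geom.} {\bf 27} (2019).

\bibitem{CuD} M. Culler and N. Dunfield. Orderability and Dehn filling. {\em Geom. Topol.} {\bf 22} (2018).

\bibitem{dunfield} N. Dunfield. Floer homology, group orderability, and taut foliations of hyperbolic 3-manifolds. {\em Geom. Topol.} {\bf 24} (2020).

\bibitem{DT} N. Dunfield and W. Thurston. Finite covers of random 3-manifolds. {\em Invent. Math.} {\bf 166} (2006).

\bibitem{EHN} D. Eisenbud, U. Hirsch and W. Neumann. Transverse foliations of Seifert bundles and self-homeomorphism of the circle. {\em Comment. Math. Helv.} {\bf 56} (1981).

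\bibitem{gabai} D. Gabai. Foliations and the topology of 3-manifolds. {\em J. Differential Geom.} {\bf 18} (1983).

\bibitem{gabai2} D. Gabai. Taut foliations of 3-manifolds and suspensions of $S^1$. {\em Ann. Inst. Fourier} {\bf 42} (1992).

\bibitem{HRRW} J. Hanselman, J. Rasmussen, S. Rasmussen and L. Watson. L-spaces, taut foliations, and graph manifolds. {\em Compos. Math.} {\bf 156} (2020).

\bibitem{juhasz} A. Juh\'asz. A survey of Heegaard Floer homology. In {\em New ideas in low dimensional topology}, World Scientific (2015).

\bibitem{KaR} T. Kalelkar and R. Roberts. Taut foliations in surface bundles with multiple boundary components. {\em Pacific J. Math.} {\bf 273} (2015).

\bibitem{KR} W. Kazez and R. Roberts. $C^0$ approximations of foliations. {\em Geom. Topol.} {\bf 21} (2017).

\bibitem{li} T. Li. Taut foliations of 3-manifolds with Heegaard genus 2. {\em Duke Math. J.} {\bf 173} (2024).

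\bibitem{LR} T. Li and R. Roberts. Taut foliations in knot complements. {\em Pacific J. Math.} {\bf 269} (2014).

\bibitem{LMW} A. Lubotzky, J. Maher and C. Wu. Random methods in 3-manifold theory. {\em Proc. Steklov Inst. Math.} {\bf 292} (2016).

\bibitem{maher} J. Maher. Random Heegaard splittings. {\em J. Topol.} {\bf 3} (2010).

\bibitem{navas} A. Navas. A remarkable family of left-ordered groups: central extensions of Hecke groups. {\em J. Algebra} {\bf 328} (2011).

\bibitem{OS} P. Ozsv\'ath and Z. Szab\'o. Holomorphic disks and genus bounds. {\em Geom. Topol.} {\bf 8} (2004).

\bibitem{roberts} R. Roberts. Taut foliations in punctured surface bundles I, II. {\em Proc. London Math. Soc.} {\bf 82}, {\bf 83} (2001).

\bibitem{RSS} R. Roberts, J. Shareshian and M. Stein. Infinitely many hyperbolic 3-manifolds which contain no Reebless foliation. {\em J. Amer. Math. Soc.} {\bf 16} (2003).

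\bibitem{thurston} W. Thurston. A norm for the homology of 3-manifolds. {\em Mem. Amer. Math. Soc.} {\bf 59}, no. 339 (1986).

\end{thebibliography}
\end{small}

\end{document}
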